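\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate,array}
\usepackage{hyperref}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spn}{span}
\newcommand{\R}{\mathbb{R}}
\newcommand{\smin}{s_{\min}}
\newcommand{\word}{\mathsf{m}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\rmkend}{$\spadesuit$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\parskip.9ex

\title[Order Barriers at Orders Nine and Ten]
{The Minimal Number of Stages for Explicit Runge-Kutta Methods of Orders Nine and Ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Explicit Runge-Kutta (RK) methods of order above four need more stages than their order. The least possible number of stages has been known only up to order eight, where Butcher determined it in 1985. This paper proves that the number is $13$ for order nine and $15$ for order ten. The lower bounds recast the order conditions as the orthogonality of two subspaces and count dimensions. When a subspace has the least possible dimension, it contains a vector that represents a non-negative polynomial and vanishes on five stages. This structure rules out twelve stages at order nine and fourteen stages at order ten. The first bound is attained by a scheme with rational coefficients that is constructed here, and the second by a scheme of Stepanov.
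\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

The cost of one step of an explicit Runge-Kutta (RK) method is governed by its number of stages $s$. Order $p$ can be reached with $s=p$ only when $p\le 4$. Beyond that, the \emph{Butcher barriers} \cite{Butcher1965,Butcher1985} require $s\ge p+1$ for $p\ge5$, $s\ge p+2$ for $p\ge7$, and $s\ge p+3$ for $p\ge8$. These bounds are attained for every $p\le 8$.

For higher orders, progress has come from constructions. The number of stages that suffices for order ten has fallen from $18$ to $15$ over fifty years \cite{Curtis1975,Hairer1978,Zhang2024,Stepanov2025}, while the lower bounds have stood at $12$ for order nine and $13$ for order ten. In this work we close both gaps. The approach comes from the theory of weak stage order by Biswas, Ketcheson, Seibold, and Shirokoff \cite{BKSS2024}, in which order barriers follow from the dimensions of a pair of orthogonal subspaces.

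\subsection{The Minimal Number of Stages}
An explicit $s$-stage RK scheme advances an approximate solution of the system $U'=F(U)$ by
\begin{equation*}
  G_i = U_n+\Delta t\sum_{j<i}a_{ij}F(G_j)\quad(1\le i\le s),\qquad
  U_{n+1}=U_n+\Delta t\sum_{j=1}^s b_jF(G_j)\;.
\end{equation*}
It is specified by a strictly lower triangular matrix $A=(a_{ij})\in\R^{s\times s}$ and a vector $b\in\R^s$. With $e=(1,\dots,1)^T$, the abscissas are $c=Ae$, and we set $C=\diag(c_1,\dots,c_s)$. The scheme has order (at least) $p$ if its one-step error is $\mathcal{O}(\Delta t^{p+1})$ for every smooth $F$ in every dimension.

\begin{definition}(Minimal number of stages)
We write $\smin(p)$ for the least $s$ such that an explicit $s$-stage RK scheme with real coefficients has order $p$.
\end{definition}

\subsection{Contribution of this Work}
This paper determines the last two entries in the following table.
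\begin{equation*}
\renewcommand\arraystretch{1.2}
\begin{array}{c|cccccccc|cc}
p&1&2&3&4&5&6&7&8&9&10\\ \hline
\smin(p)&1&2&3&4&6&7&9&11&\mathbf{13}&\mathbf{15}
\end{array}
\end{equation*}
No simplifying assumption is imposed on the scheme: abscissas may coincide, and weights may vanish or be negative. The proofs can be checked without a computer.

After collecting notation and earlier results (\S\ref{sec:background}), we introduce the orthogonal subspaces, bound their dimensions, and analyze the case of equality (\S\ref{sec:bounds}). This gives $\smin(9)\ge13$ and $\smin(10)\ge14$. A closer study of the two middle stages then excludes fourteen stages at order ten (\S\ref{sec:ten}). In \S\ref{sec:nine} we construct a thirteen-stage scheme of order nine. The examples in \S\ref{sec:examples} compare the bounds with known schemes.

\section{Background on Order Barriers}
\label{sec:background}
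This section fixes notation (\S\ref{subsec:notation}), isolates the order conditions that enter the lower bounds (\S\ref{subsec:moments}), and reviews the literature (\S\ref{subsec:prior}).

\subsection{Fundamentals and Notation}
\label{subsec:notation}
We write $\Pi_k$ for the real polynomials of degree at most $k$, and use the operators
\begin{equation*}
 (Xf)(x)=xf(x),\qquad (Jf)(x)=\int_0^x f,\qquad (J^*f)(x)=\int_x^1 f\;.
\end{equation*}
Here $J^*$ is the adjoint of $J$ in $L^2(0,1)$. Integration by parts gives, for every $a\in\R$,
\begin{equation}\label{eq:parts}
 (x-a)Jf=J\big((x-a)f\big)+J^2f\;.
\end{equation}
Moreover,
\begin{equation}\label{eq:independent}
 f,\ xf,\ Jf\ \text{ are linearly independent unless $f$ is a multiple of a monomial.}
\end{equation}
Indeed, if $f\ne0$ and $Jf=(\lambda_1x+\lambda_0)f$, the lowest order term shows that $\lambda_0=0$. Every power $x^k$ present in $f$ must then satisfy $\lambda_1=1/(k+1)$.

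The unit vectors of $\R^n$ are $e_1,\dots,e_n$, and $\circ$ is the component-wise product. The \emph{leading index} of a non-zero vector is the position of its first non-zero entry. Let
\begin{equation*}
 T_i:=\{v\in\R^n\;|\;v_1=\dots=v_i=0\},\qquad 0\le i\le n\;.
\end{equation*}
If $A$ is strictly lower triangular and $C=\diag(c_1,\dots,c_n)$, then
\begin{equation*}
 AT_{i-1}\subseteq T_i,\qquad CT_i\subseteq T_i,\qquad (C-c_iI)T_{i-1}\subseteq T_i\;.
\end{equation*}
As in \cite{BKSS2024}, $[\,\cdot\,]_i$ denotes truncation of a vector or subspace to the first $i$ entries, and of a matrix to its leading $i\times i$ block. Then $[Av]_i=[A]_i[v]_i$ and $[Cv]_i=[C]_i[v]_i$.

\subsection{Order Conditions and Moment Systems}
\label{subsec:moments}
To each rooted tree $\theta$ with $|\theta|$ vertices, assign a vector $\Phi_\theta$ and a polynomial $\varphi_\theta\in\Pi_{|\theta|-1}$. For the single vertex these are $e$ and $1$. If the branches at the root of $\theta$ are $\theta_1,\dots,\theta_r$, then
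\begin{equation*}
 \Phi_\theta=(A\Phi_{\theta_1})\circ\dots\circ(A\Phi_{\theta_r}),\qquad
 \varphi_\theta=(J\varphi_{\theta_1})\cdots(J\varphi_{\theta_r})\;.
\end{equation*}
Butcher's theorem \cite[Chap.~II.2]{HNW1993} states that a scheme has order $p$ if and only if
\begin{equation}\label{eq:trees}
 b^T\Phi_\theta=\int_0^1\varphi_\theta\dx\qquad\text{for all }|\theta|\le p\;.
\end{equation}
(The integral is the reciprocal of the density of $\theta$.) Adding a new root to a tree applies $A$ to $\Phi_\theta$ and $J$ to $\varphi_\theta$. Attaching a leaf to the root applies $C$ and $X$. Hence, for every word $\word$ of length at most $p-1$ in two non-commuting letters,
\begin{equation}\label{eq:words}
 b^T\word(A,C)\,e=\int_0^1\word(J,X)1\dx\;.
\end{equation}
The lower bounds use only \eqref{eq:words}. To treat the first and last stages alike, we pass to a slightly more general object.

\begin{definition}(Moment system)
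Let $A\in\R^{n\times n}$ be strictly lower triangular, $C=\diag(c_1,\dots,c_n)$ any real diagonal matrix, $u,w\in\R^n$, and $\nu,\mu\in\{0,1\}$. We call $(A,C,u,w)$ a moment system of size $n$, type $(\nu,\mu)$, and degree $L$ if
\begin{equation*}
 w^T\word(A,C)\,u=\int_0^1(1-x)^\mu\;\word(J,X)x^\nu\dx
 \qquad\text{for all words of length at most }L\;.
\end{equation*}
Its dual is $(A^T,I-C,w,u)$ with the order of the indices reversed. The system is regular if $u$ lies in the span of the vectors $\word(A,C)u$, and $w$ in the span of the vectors $\word(A^T,I-C)w$, where $\word$ runs over all non-empty words.
\end{definition}

Taking adjoints and substituting $x\mapsto1-x$ shows that the dual is a moment system of type $(\mu,\nu)$ and degree $L$. The dual of a regular system is regular.

\subsection{Prior Work on the Number of Stages}
\label{subsec:prior}
Butcher's proofs of the barriers \cite{Butcher1965,Butcher1985} already exploit the rank of matrices formed by pairing left and right vectors on the interior stages. Eleven-stage schemes of order eight are given in \cite{CooperVerner1972}. For order ten, Curtis \cite{Curtis1975} used $18$ stages and Hairer \cite{Hairer1978} used $17$, and Zhang \cite{Zhang2024} found a scheme with $16$ by numerical search. Apart from \eqref{eq:trees}, the only result on RK methods that our proofs take from the literature is the following.

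\begin{theorem}\label{thm:Stepanov}(Stepanov \cite{Stepanov2025})
There is an explicit RK scheme with real coefficients, $15$ stages, and order $10$.
\end{theorem}

For order nine, Khashin \cite{Khashin2009} reported thirteen-stage schemes found by a symbolic-numeric computation, and we claim no priority for that stage count. The exact construction in \S\ref{sec:nine} makes our result independent of numerical evidence. It uses filtrations by residual spaces and repeated abscissas in the manner of \cite{Khashin2009,Khashin2013,Stepanov2025}; see also \cite{HeHuang2026}. The duality between left and right residuals is developed in \cite{Stepanov2025}.

The template for our lower bounds is \cite{BKSS2024}. There, weak stage order is expressed as the orthogonality of the $A^T$-invariant space generated by $b$ and the $A$-invariant space generated by the stage order residuals. The two dimensions add up to at most $s$, and for triangular $A$ the second is estimated on leading blocks. Explicit schemes are treated this way in \cite{BKRSS2023}. For classical order, we replace the invariant spaces by spaces generated by words of bounded length in both $A$ and $C$.

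Also closely related are the barriers of Owren and Zennaro \cite{OwrenZennaro1991} for \emph{continuous} explicit schemes, which bound the dimension of the span of the vectors $\Phi_\theta$. Lemma~\ref{lem:growth} is an analogue of their estimate. The pair of equal abscissas found in the proof of Lemma~\ref{lem:equality} occurs in their eight-stage continuous scheme of order five \cite{OwrenZennaro1992}.

\section{Bounds on the Number of Stages via Orthogonal Subspaces}
\label{sec:bounds}
The results of the paper are as follows.

\begin{theorem}\label{thm:main}(Main Result)
The minimal number of stages of an explicit RK scheme satisfies
\begin{equation*}
 \smin(9)=13\qquad\text{and}\qquad\smin(10)=15\;.
\end{equation*}
In addition, $\smin(p)\ge\lceil 3p/2\rceil$ for $p\ge11$.
\end{theorem}

The lower bounds come from a statement about moment systems.

\begin{theorem}\label{thm:systems}(Main Result for Moment Systems)
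A regular moment system of size $n$ and degree $L$ satisfies:
\begin{enumerate}
 \item If $L=6$, then $n\ge11$.
 \item If $L=7$, then $n\ge12$; and $n\ge13$ if the type is $(1,1)$.
 \item If $L\ge8$, then $n\ge L+\lfloor L/2\rfloor+3$.
\end{enumerate}
\end{theorem}

\begin{remark}(Order barriers)
In the form used by Butcher, Theorem~\ref{thm:main} gives $s\ge p+4$ for $p\ge9$ and $s\ge p+5$ for $p\ge10$. Each barrier is attained at the first order to which it applies. \rmkend
\end{remark}

\subsection{A Pair of Orthogonal Subspaces}
\label{subsec:pair}
Fix a moment system of type $(\nu,\mu)$ and degree $L$. For $0\le k\le L$, and with $\word$ running over the words of length at most $k$, let
\begin{equation*}
 V_k:=\spn\{\word(A,C)u\},\qquad W_k:=\spn\{\word(A^T,C)w\},\qquad
 K_k:=V_k\cap W_{L-k}^\perp\;.
\end{equation*}
All three sequences are nested. We write $\tilde K_k:=W_k\cap V_{L-k}^\perp$ for the counterpart of $K_k$ in the dual system.

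Let $\mathsf{P}$ be a linear combination of words of length at most $k$. We say that $\mathsf{P}(A,C)u\in V_k$ \emph{represents} the polynomial $\mathsf{P}(J,X)x^\nu\in x^\nu\Pi_k$. Likewise, $\mathsf{P}(A^T,C)w\in W_k$ represents $\mathsf{P}(J^*,X)(1-x)^\mu\in(1-x)^\mu\Pi_k$. Every polynomial in these two spaces is represented, already by powers of $C$. If $v\in V_k$ represents $f$, then $Av$ and $Cv$ in $V_{k+1}$ represent $Jf$ and $xf$.

By the definition of a moment system, if $v\in V_k$ represents $f$ and $y\in W_j$ represents $g$, then
\begin{equation}\label{eq:pairing}
 y^Tv=\int_0^1 gf\dx\qquad\text{whenever } j+k\le L\;.
\end{equation}
In particular, two vectors of $V_k$ that represent the same polynomial differ by an element of $K_k$.

Suppose that $2k\le L$. The weight $x^\nu(1-x)^\mu$ is positive on $(0,1)$, so no non-zero element of $x^\nu\Pi_k$ is orthogonal to $(1-x)^\mu\Pi_k$. By \eqref{eq:pairing}, each $v\in V_k$ then represents exactly one polynomial $\pi v$. The linear map $\pi:V_k\to x^\nu\Pi_k$ is onto and has kernel $K_k$, so
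\begin{equation}\label{eq:dimV}
 \dim V_k=k+1+\dim K_k\qquad(2k\le L)\;.
\end{equation}
Applying \eqref{eq:dimV} to the dual system, and using that $W_j$ and $K_{L-j}$ are orthogonal subspaces of $\R^n$, we obtain:

\begin{lemma}\label{lem:count}
A moment system of size $n$ and degree $L$ satisfies
\begin{equation}\label{eq:count}
 n\ge j+1+\dim\tilde K_j+\dim K_{L-j},\qquad\text{where } j=\lfloor L/2\rfloor\;.
\end{equation}
\end{lemma}

The argument now has three steps. Step~1 (\S\ref{subsec:step1}) turns a RK scheme into a regular moment system. Step~2 (\S\ref{subsec:step2}) shows that $\dim K_k\ge k$. Step~3 (\S\ref{subsec:step3}) describes the case $\dim K_3=3$ and improves the bound for $k\ge4$.

\subsection{(Step 1) Reduction to a Regular Moment System}
\label{subsec:step1}
The first stage of an explicit scheme can always be discarded. If the result is not regular, one further dimension can be removed.

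\begin{lemma}\label{lem:reduction}
If an explicit $s$-stage RK scheme has order $p\ge4$, then there is a regular moment system of
\begin{enumerate}
 \item[(a)] type $(1,0)$, degree $p-2$, and size $s-1$; or of
 \item[(b)] type $(1,1)$, degree $p-3$, and size at most $s-2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The vector $c=Ce$ lies in $T_1$, which is invariant under $A$ and $C$. Delete the first index from $A$, $C$, $b$, $c$, and keep the same names. By \eqref{eq:words}, $(A,C,c,b)$ is a moment system of type $(1,0)$, degree $p-2$, and size $s-1$. Choose a polynomial $g$ with $g(0)=0$ that equals $1$ at all non-zero values of $c_i$ and of $1-c_i$. Then $c=g(C)c$, which is the first half of regularity.

Let $W'$ be the span of the vectors $\word(A^T,I-C)b$ over all non-empty words. If $b\in W'$, then (a) holds. Otherwise $\dim W'\le s-2$. The space $W'$ is invariant under $A^T$ and $C$, and it contains $w:=(I-C)b$, which satisfies $w=g(I-C)w$.

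Since $W'$ is $C$-invariant, it is the direct sum of its intersections with the eigenspaces of $C$. Gaussian elimination in each of them gives a basis of $W'$ that consists of eigenvectors of $C$ whose last non-zero entries occupy distinct positions. Order the basis by increasing position, and let it form the rows of a matrix $M$. Since $A^T$ moves the last non-zero entry of a vector to an earlier position,
\begin{equation*}
 MA=\hat AM,\qquad MC=\hat CM,\qquad w=M^T\hat w\;,
\end{equation*}
with $\hat A$ strictly lower triangular and $\hat C$ diagonal. Put $\hat u:=Mc$. Then $\hat w^T\word(\hat A,\hat C)\hat u=b^T(I-C)\word(A,C)c$ for every word, so $(\hat A,\hat C,\hat u,\hat w)$ has type $(1,1)$ and degree $p-3$. It is regular, because $\hat u=g(\hat C)\hat u$ and, as $M^T$ is injective, $\hat w=g(I-\hat C)\hat w$.
\end{proof}

\subsection{(Step 2) A Lower Bound on the Dimension of \texorpdfstring{$K_k$}{K}}
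\label{subsec:step2}
For the rest of this section the moment system is regular. We estimate $K_{k+1}$ on a leading block whose entries carry almost no information about the represented polynomial.

\begin{lemma}\label{lem:truncation}(Truncation)
Let $k<L$. If every polynomial in $x^{\nu+1}\Pi_k$ is represented by a vector of $V_{k+1}\cap T_i$, then $\dim[K_{k+1}]_i\ge\dim[V_k]_i$.
\end{lemma}
\begin{proof}
A vector of $AV_k+CV_k$ represents a polynomial in $x^{\nu+1}\Pi_k$. It therefore differs from a vector of $T_i$ by an element of $K_{k+1}$. Thus
\begin{equation*}
 [AV_k+CV_k]_i\subseteq[K_{k+1}]_i\qquad\text{and}\qquad
 [V_{k+1}]_i=[K_{k+1}]_i+\spn\{[u]_i\}\;.
\end{equation*}
If $[V_{k+1}]_i$ is larger than $[V_k]_i$, the second relation proves the claim. Otherwise $[V_k]_i$ is invariant under $[A]_i$ and $[C]_i$, and contains $[\word(A,C)u]_i$ for words of any length. The first relation then places $[\word(A,C)u]_i$ in $[K_{k+1}]_i$ for every non-empty word. By regularity $[u]_i\in[K_{k+1}]_i$, so $[K_{k+1}]_i=[V_k]_i$.
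\end{proof}

For $2k<L$, let $i_k$ be the least index $i$ with $\pi(V_k\cap T_i)\ne x^\nu\Pi_k$. Since $T_0=\R^n$ and $T_n=\{0\}$, we have $1\le i_k\le n$. The sequence $i_k$ is non-decreasing, because $T_i$ is $C$-invariant and $\Pi_k+x\Pi_k=\Pi_{k+1}$.

\begin{lemma}\label{lem:growth}(Growth of $K_k$)
If $2k<L$, then $K_{k+1}\ne K_k$ and $\dim[K_{k+1}]_{i_k}\ge k+1$.
\end{lemma}
\begin{proof}
Let $i=i_k$. The vectors of $V_k\cap T_{i-1}$ represent all of $x^\nu\Pi_k$. Their images under $A$ lie in $V_{k+1}\cap T_i$ and represent all of $x^{\nu+1}\Pi_k$, so Lemma~\ref{lem:truncation} applies. Moreover $[V_k]_i\ne[K_k]_i$, since otherwise $V_k=K_k+(V_k\cap T_i)$, contrary to the choice of $i$. Hence
\begin{equation*}
 \dim[K_{k+1}]_{i_k}\ge\dim[V_k]_{i_k}>\dim[K_k]_{i_k}\;.
\end{equation*}
This proves the first claim. The second follows by induction, using $i_{k-1}\le i_k$.
\end{proof}

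\subsection{(Step 3) The Case of Equality}
\label{subsec:step3}
If $K_3$ is as small as Lemma~\ref{lem:growth} allows, then beyond the first few indices a relation between polynomials becomes an exact relation between vectors. This forces one particular polynomial to appear.

\begin{lemma}\label{lem:equality}(Structure when $\dim K_3=3$)
Let $L\ge6$ and $\dim K_3=3$. Then there are a real number $a\ne0$ and a vector $z\in V_2$ that represents $\Omega'$, where
\begin{equation*}
 \Omega(x):=x^{\nu+1}(x-a)^2\;.
\end{equation*}
The leading index $m$ of $z$ satisfies $c_m\ne a$ and $m\ge\dim[V_2]_m\ge5$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:growth} and \eqref{eq:dimV}, we have $\dim K_2=2$, $\dim V_3=7$, and
\begin{equation}\label{eq:injective}
 K_2\cap T_{i_1}=\{0\},\qquad K_3\cap T_{i_2}=\{0\}\;.
\end{equation}
The space $V_1\cap T_{i_1-1}$ has dimension at least $2$, so there is a non-zero $v\in V_1\cap T_{i_1}$. Let $j>i_1$ be its leading index, $a:=c_j$, and $\omega:=\pi v$. By \eqref{eq:injective}, $\omega\ne0$, and $v$ is the only vector of $V_2\cap T_{i_1}$ that represents $\omega$. Since $v\notin T_j$, it follows that $i_2\le j$. Therefore
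\begin{equation}\label{eq:injective2}
 K_3\cap T_j=\{0\}\;.
\end{equation}

\emph{(i) The polynomial $\omega$ is not a multiple of a monomial.}
Suppose it is a multiple of $x^k$, and let $v':=Cv$, which is non-zero because it represents $x\omega$. By \eqref{eq:injective}, $v'=(k+1)Av\in T_j$. By \eqref{eq:injective2}, $Cv'=(k+2)Av'$. At the leading index $i$ of $v'$, the last equation reads $c_iv_i'=0$. This contradicts $v'_i=c_iv_i\ne0$.

After scaling $v$, we thus have $\omega=x^\nu(x-r)$ with $r\ne0$. Define
\begin{equation*}
 v^{(1)}:=Av,\qquad v^{(2)}:=(C-aI)v,\qquad \eta:=(x-a)\omega\;.
\end{equation*}
Both vectors lie in $V_2\cap T_j$. The vectors $v,v^{(1)},v^{(2)}$ represent $\omega,J\omega,\eta$, which form a basis of $x^\nu\Pi_2$ by \eqref{eq:independent}. Let $l>j$ be the smaller of the leading indices of $v^{(1)}$ and $v^{(2)}$. Then $Av^{(1)},Av^{(2)}\in V_3\cap T_l$. Since $\dim[K_2]_{i_1}=2$, and $V_2$ contains vectors with the leading indices $j$ and $l$, we have $\dim[V_2]_l\ge4$. With $\dim V_3=7$, $\dim K_3=3$, and Lemma~\ref{lem:truncation}, this gives
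\begin{equation}\label{eq:star}
 \dim(V_3\cap T_l)\le3\qquad\text{and}\qquad x^{\nu+1}\Pi_2\not\subseteq\pi(V_3\cap T_l)\;.
\end{equation}

\emph{(ii) The abscissa $c_l$ equals $a$.}
By \eqref{eq:parts} and \eqref{eq:injective2},
\begin{equation*}
 (C-aI)v^{(1)}=Av^{(1)}+Av^{(2)}\in T_l\;.
\end{equation*}
If $c_l\ne a$, this forces $Av=v^{(1)}\in T_l$. The vectors $Av,Av^{(1)},Av^{(2)}$ of $V_3\cap T_l$ then represent a basis of $J(x^\nu\Pi_2)=x^{\nu+1}\Pi_2$, contrary to \eqref{eq:star}.

\emph{(iii) The polynomial $\eta$ is a multiple of $\Omega'$.}
By (ii), $v^{(2)}_l=(c_l-a)v_l=0$. So $v^{(2)},Cv^{(2)},Av^{(2)}$ lie in $V_3\cap T_l$. By \eqref{eq:independent} and \eqref{eq:star}, the polynomials $\eta,x\eta,J\eta$ form a basis of $\pi(V_3\cap T_l)$. For $a=0$ they would span $x^{\nu+1}\Pi_2$, hence $a\ne0$. Since $Av^{(1)}\in V_3\cap T_l$, we can write
\begin{equation*}
 J^2\omega=\lambda_0\eta+\lambda_1x\eta+\lambda_2J\eta\;.
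\end{equation*}
The left side is divisible by $x^{\nu+2}$, and the lowest term of $\eta$ is $arx^\nu\ne0$. Thus $\lambda_0=0$ and $\lambda_2=-(\nu+1)\lambda_1$. Differentiation yields
\begin{equation*}
 x^{\nu+1}\Big(\frac{x}{\nu+2}-\frac{r}{\nu+1}\Big)=J\omega
 =\lambda_1(x\eta'-\nu\eta)=\lambda_1x^{\nu+1}(2x-a-r)\;.
\end{equation*}
Comparing the non-zero roots gives $(\nu+3)r=(\nu+1)a$, that is, $(\nu+3)\eta=\Omega'$.

Set $z:=(\nu+3)v^{(2)}$. Its leading index $m$ exceeds $l$, so $\dim[V_2]_m\ge5$. Finally, $0\ne z_m=(\nu+3)(c_m-a)v_m$ shows that $c_m\ne a$.
\end{proof}

In the setting of Lemma~\ref{lem:equality}, let $\gamma:=c_m$. Then
\begin{equation}\label{eq:z}
 z^{(1)}:=Az\ \text{ represents }\ \Omega,\qquad
 z^{(2)}:=(C-\gamma I)z\ \text{ represents }\ (x-\gamma)\Omega'\;,
\end{equation}
and both vectors lie in $V_3\cap T_m\subseteq V_3\cap T_5$.

\begin{corollary}\label{cor:K4}
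Let $L\ge7$.
\begin{enumerate}
 \item[(a)] If $\dim K_3=3$, then every polynomial in $x^{\nu+1}\Pi_3$ is represented by a vector of $V_4\cap T_m$.
 \item[(b)] In every case, $\dim K_k\ge k+1$ for $4\le k\le\lceil L/2\rceil$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), the vectors $Az^{(1)}$, $Cz^{(2)}$, $z^{(1)}$, $(C-aI)z^{(1)}$ represent
\begin{equation*}
 J\Omega,\qquad x(x-\gamma)\Omega',\qquad\Omega,\qquad(x-a)\Omega\;.
\end{equation*}
These polynomials lie in $x^{\nu+1}\Pi_3$. Since $\Omega$ has constant sign between $0$ and $a$, and $a\notin\{0,\gamma\}$, they vanish at $a$ to the exact orders $0,1,2,3$. So they form a basis.

For (b), by Lemma~\ref{lem:growth} it suffices to treat $k=4$. If $\dim K_3\ge4$, that lemma gives $\dim K_4\ge5$. If $\dim K_3=3$, then (a) and Lemma~\ref{lem:truncation} give $\dim K_4\ge\dim[V_3]_m\ge5$.
\end{proof}

We can now assemble the main results. Two ingredients, Theorems~\ref{thm:ten} and~\ref{thm:nine}, are proved in the next two sections.

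\begin{proof}(Of Theorem~\ref{thm:systems})
For $L=6$, inequality \eqref{eq:count} and Lemma~\ref{lem:growth} give $n\ge4+3+3$. If $n=10$, then $\dim K_3=\dim\tilde K_3=3$. By \eqref{eq:z}, a vector $z^{(1)}\in V_3$ whose first five entries vanish represents $x^{\nu+1}(x-a)^2$. By duality, a vector $y^{(1)}\in W_3$ whose last five entries vanish represents $(1-x)^{\mu+1}(x-\beta)^2$ for some real $\beta$. The two supports are disjoint, so \eqref{eq:pairing} gives
\begin{equation*}
 0=(y^{(1)})^Tz^{(1)}=\int_0^1x^{\nu+1}(1-x)^{\mu+1}(x-a)^2(x-\beta)^2\dx>0\;.
\end{equation*}
This contradiction proves (1).

For $L=7$, inequality \eqref{eq:count}, Lemma~\ref{lem:growth}, and Corollary~\ref{cor:K4} give $n\ge4+3+5$. Theorem~\ref{thm:ten} excludes equality for the type $(1,1)$. For $L\ge8$, Corollary~\ref{cor:K4} applies to both dimensions in \eqref{eq:count}, which gives (3).
\end{proof}

\begin{proof}(Of the Main Result, Theorem~\ref{thm:main})
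Apply Theorem~\ref{thm:systems} to the two alternatives of Lemma~\ref{lem:reduction}. For $p=9$ we get $s-1\ge12$ or $s-2\ge11$. For $p=10$ we get $s-1\ge15$ or $s-2\ge13$. For $p\ge11$ we get $s\ge p+1+\lfloor p/2\rfloor$ or $s\ge p+\lfloor(p+1)/2\rfloor$. These are the stated lower bounds. The upper bounds are Theorems~\ref{thm:nine} and~\ref{thm:Stepanov}.
\end{proof}

\section{Exclusion of Fourteen Stages at Order Ten}
\label{sec:ten}
A fourteen-stage scheme of order ten would lead to a system of size $12$. The vectors from Step~3 and their duals then overlap in two positions, and the overlap imposes more conditions than their parameters can satisfy.

\begin{theorem}\label{thm:ten}
There is no regular moment system of type $(1,1)$, degree $7$, and size $12$.
\end{theorem}

Suppose that there is one. By \eqref{eq:count}, Lemma~\ref{lem:growth}, and Corollary~\ref{cor:K4}, we have $\dim\tilde K_3=3$, and by duality $\dim K_3=3$. So Lemma~\ref{lem:equality} applies on both sides. It provides real numbers $a\notin\{0,\gamma\}$ and $\beta\notin\{1,\tilde\gamma\}$ such that, with
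\begin{equation*}
 \phi:=x(x-a),\qquad\psi:=(x-1)(x-\beta),\qquad\Omega=\phi^2,\qquad\tilde\Omega:=\psi^2\;,
\end{equation*}
the following holds. The vectors $z^{(1)},z^{(2)}\in V_3$ of \eqref{eq:z} are supported in $\{6,\dots,12\}$. Their duals $y^{(1)},y^{(2)}\in W_3$ are supported in $\{1,\dots,7\}$ and represent $\tilde\Omega$ and $(x-\tilde\gamma)\tilde\Omega'$. Define
\begin{equation*}
 M_0:=\int_0^1\tilde\Omega\,\Omega\dx,\qquad
 M_1:=\int_0^1x\,\tilde\Omega\,\Omega\dx,\qquad
 N:=\int_0^1\tilde\Omega\,J\Omega\dx\;.
\end{equation*}
These are polynomials in $a,\beta$ with rational coefficients, and $M_0,N>0$ for all real $a,\beta$.

\begin{lemma}\label{lem:necessary}(Necessary conditions on the abscissas)
In this situation,
\begin{gather}
 \int_0^1(x-\gamma)(x-\tilde\gamma)\,\phi\,\psi\,f\dx=0
 \qquad\text{for } f\in\{\phi'\psi',\ x\phi'\psi',\ \phi\psi',\ \phi'\psi\}\;,\label{eq:four}\\
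 \gamma=\frac{M_1-N}{M_0},\qquad\tilde\gamma=\frac{M_1+N}{M_0}\;.\label{eq:two}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{eq:pairing} and the supports, $0<N=(y^{(1)})^TAz^{(1)}=y^{(1)}_7a_{76}\,z^{(1)}_6$. Hence $z^{(1)}_6\ne0$.

Next, the restrictions of $y^{(1)}$ and $y^{(2)}$ to the positions $6,7$ are linearly independent. Otherwise a non-trivial combination of them is supported in $\{1,\dots,5\}$. It represents some $g\in(1-x)\Pi_3$, and $g\ne0$ because $\tilde\Omega$ and $(x-\tilde\gamma)\tilde\Omega'$ vanish at $\beta$ to different orders. The combination is orthogonal to $V_4\cap T_5$. By Corollary~\ref{cor:K4}(a) and \eqref{eq:pairing}, $g$ is orthogonal to $x^2\Pi_3$. This is impossible, since the weight $x^2(1-x)$ is positive.

By \eqref{eq:parts}, the vector $(C-\gamma I)z^{(1)}-Az^{(1)}-Az^{(2)}\in V_4\cap T_5$ represents $0$. It is therefore orthogonal to $y^{(1)}$ and $y^{(2)}$, so its entries $6$ and $7$ vanish. Entry $6$ is $(c_6-\gamma)z^{(1)}_6$, whence $c_6=\gamma$. It follows that $z^{(2)}=(C-\gamma I)z$ and $(C-\gamma I)z^{(1)}$ lie in $T_6$. By duality, $y^{(2)}$ and $(C-\tilde\gamma I)y^{(1)}$ are supported in $\{1,\dots,6\}$. Thus the four numbers
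\begin{equation*}
 (y^{(2)})^Tz^{(2)},\quad (y^{(2)})^TCz^{(2)},\quad
 (y^{(2)})^T(C-\gamma I)z^{(1)},\quad (y^{(1)})^T(C-\tilde\gamma I)z^{(2)}
\end{equation*}
vanish. In view of \eqref{eq:pairing}, $\Omega'=2\phi\phi'$, and $\tilde\Omega'=2\psi\psi'$, this is \eqref{eq:four}.

Finally, $Az^{(2)}\in T_7$ and $Az^{(1)}\in T_6$. Integrating by parts, we find
\begin{align*}
 0&=(y^{(1)})^TAz^{(2)}=\int_0^1\tilde\Omega\,J\big((x-\gamma)\Omega'\big)\dx=M_1-\gamma M_0-N\;,\\
 0&=(y^{(2)})^TAz^{(1)}=\int_0^1(x-\tilde\gamma)\,\tilde\Omega'\,J\Omega\dx=-(M_1-\tilde\gamma M_0+N)\;,
\end{align*}
which is \eqref{eq:two}.
\end{proof}

\begin{proof}(Of Theorem~\ref{thm:ten})
We show that \eqref{eq:four} and \eqref{eq:two} have no common real solution with $a\ne0$ and $\beta\ne1$. The case $a=1+\beta$ is a computation in one variable, given in Appendix~\ref{app:exceptional}.

Let $a\ne1+\beta$, so that the roots $a/2$ of $\phi'$ and $(1+\beta)/2$ of $\psi'$ differ. Of the four polynomials $f$ in \eqref{eq:four}, only $\phi\psi'$ is non-zero at the first root, and only $\phi'\psi$ at the second. The remaining two are independent, so the four form a basis of $\Pi_3$. Hence
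\begin{equation*}
 (x-a)(x-\beta)(x-\gamma)(x-\tilde\gamma)
\end{equation*}
is the orthogonal polynomial of degree four for the weight $x(1-x)$. In the variable $\xi=2x-1$ it is a multiple of $21\xi^4-14\xi^2+1$. This polynomial is irreducible over $\mathbb{Q}$, by Eisenstein's criterion at the prime $7$ applied to its reversal.

Let $\mathcal{G}$ be the Galois group of $\mathbb{Q}(a,\beta,\gamma,\tilde\gamma)$ over $\mathbb{Q}$. It permutes the four real roots transitively. By \eqref{eq:two}, $\tilde\gamma-\gamma=2N(a,\beta)/M_0(a,\beta)$. Applying $\sigma\in\mathcal{G}$ gives
\begin{equation*}
 \sigma\tilde\gamma-\sigma\gamma=\frac{2N(\sigma a,\sigma\beta)}{M_0(\sigma a,\sigma\beta)}>0\;.
\end{equation*}
By transitivity, however, the left side sums to zero over $\mathcal{G}$. This is a contradiction.
\end{proof}

\section{A Thirteen-Stage Scheme of Order Nine}
\label{sec:nine}
For thirteen stages, \eqref{eq:count} still forces the structure of Step~3 on one side. We place it in the last stages, prescribe the two families of orthogonal spaces, and recover $A$ from them.

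\begin{theorem}\label{thm:nine}
There is an explicit RK scheme with rational coefficients, $13$ stages, and order $9$.
\end{theorem}

\begin{table}[ht]
\begin{equation*}
\renewcommand\arraystretch{1.15}
\begin{array}{c|c|c|c|c}
 i&c_i&b_i&d_i&\rho_i\\ \hline
 1&0&89/1680&-2/21&0\\
 2&1/6&0&0&0\\
 3&1/3&0&0&0\\
 4&1/2&0&0&0\\
 5&1/3&-729/2800&-324/175&-5/27\\
 6&2/3&-729/1120&-81/49&-10/27\\
 7&1/5&78125/199584&12500/14553&-3/125\\
 8&2&-1/453600&-1/4725&30\\
 9&1/2&656/945-64/797&128/63+256/797&-75/284\\
 10&1/2&64/797&-256/797&7/16\\
 11&3/4&2048/5775&2048/5775&-15/64\\
 12&3/4&2048/5775&2048/5775&-15/64\\
 13&1&71/1120&0&15/71
\end{array}
\end{equation*}
\caption{Abscissas, weights, and two auxiliary vectors.}
\label{tab:data}
\end{table}

Take $c,b,d,\rho$ from Table~\ref{tab:data}, and let $C=\diag(c)$ and $\delta:=b_{12}(e_{12}-e_{11})$. Polynomials act on $c$ component-wise. The relation $c=Ae$ will be part of Lemma~\ref{lem:A}.

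\begin{lemma}\label{lem:data}
The vectors in Table~\ref{tab:data} satisfy
\begin{gather*}
 b^Tc^k=\tfrac1{k+1}\ \ (0\le k\le8),\qquad d^Tc^k=0\ \ (0\le k\le5)\;,\\
 b^TC^k\rho=0\ \ (0\le k\le4),\qquad d^T\rho=d^TC\rho=0,\qquad b^T(\rho\circ\rho)=0\;.
\end{gather*}
\end{lemma}
\begin{proof}
The first line is a direct computation. After adding entries with equal abscissas, $b$ is the interpolatory rule on the eight points $0,\frac15,\frac13,\frac12,\frac23,\frac34,1,2$, whose node polynomial has integral zero over $[0,1]$. In the same way, $d$ is a multiple of the sixth divided difference on the seven points other than $1$.

For the second line, let $R(x)=x(7x^2-7x+1)$. One checks on monomials that $\int_0^1Rf\dx=-\frac2{15}f(\frac12)+\frac1{20}f(1)$ for $f\in\Pi_4$; in particular $\int_0^1R^2\dx=\frac1{10}$. Outside the positions $2,3,4$, where $b$ and $d$ vanish, we have $\rho=R(c)+\epsilon$ with $\epsilon=\frac{63}{568}e_9+\frac{13}{16}e_{10}-\frac{56}{71}e_{13}$. The claims now follow from the first line and
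\begin{equation*}
 b_9\epsilon_9+b_{10}\epsilon_{10}=\tfrac2{15},\qquad b_{13}\epsilon_{13}=-\tfrac1{20},\qquad
 d_9\epsilon_9+d_{10}\epsilon_{10}=0,\qquad b^T(\epsilon\circ\epsilon)=\tfrac1{10}\;.\qedhere
\end{equation*}
\end{proof}

Let $D_0=D_1=Q_0=Q_1=\{0\}$ and
\begin{align*}
 D_2&:=\spn\{\delta\},& D_3&:=\spn\{\delta,d\},& D_4&:=\spn\{\delta,d,Cd\}\;,\\
 Q_2&:=\spn\{e_2\},& Q_3&:=\spn\{e_2,e_3\},& Q_4&:=\spn\{e_2,e_3,e_4,\rho\}\;.
\end{align*}
Put $Y_j:=\{g(C)b\;|\;g\in\Pi_j\}+D_j$ for $j\le4$, and $Q_k:=Y_{8-k}^\perp$ for $5\le k\le8$. Note that $\delta$ is orthogonal to $Q_4$ and to all powers of $c$. By Lemma~\ref{lem:data} we have $Q_4\perp Y_4$, so $Q_0\subseteq\dots\subseteq Q_8=b^\perp$. The same lemma shows that for $j\le4$, $j+k\le8$, $g\in\Pi_j$, and $f\in\Pi_k$,
\begin{equation}\label{eq:pairing9}
 y^Tv=\int_0^1gf\dx\qquad\text{if } y\in g(C)b+D_j\text{ and }v\in f(c)+Q_k\;.
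\end{equation}
In particular, each $y\in Y_j$ determines its polynomial $g$.

We now define $A$. Its first seven rows vanish outside the columns $1,\dots,6$, where they are
\begin{equation}\label{eq:toprows}
\renewcommand\arraystretch{1.3}
\begin{pmatrix}
 0&0&0&0&0&0\\
 \frac16&0&0&0&0&0\\
 0&\frac13&0&0&0&0\\
 \frac18&0&\frac38&0&0&0\\
 \frac7{54}&0&\frac5{18}&-\frac2{27}&0&0\\
 \frac4{27}&0&\frac59&\frac8{27}&-\frac13&0\\
 \frac{131}{1250}&0&\frac9{250}&-\frac{86}{625}&\frac{102}{625}&\frac{21}{625}
\end{pmatrix}.
\end{equation}
For a polynomial $h$ in the variable $t=1-x$, write $\langle h\rangle:=h(I-C)b$, and set
\begin{align*}
 y_{13}&:=\langle1\rangle,& y'_{13}&:=\langle t\rangle\;,\\
 y_{12}&:=\langle t\rangle,& y'_{12}&:=\langle\tfrac12t^2\rangle-\tfrac1{32}\delta\;,\\
 y_{11}&:=\langle t\rangle-\tfrac14\delta,& y'_{11}&:=\langle\tfrac12t^2\rangle-\tfrac1{32}d\;,\\
 y_{10}&:=\langle t(t-\tfrac14)\rangle,& y'_{10}&:=\langle\tfrac13t^3-\tfrac18t^2\rangle+\tfrac1{384}d\;,\\
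 y_9&:=y'_{10},& y'_9&:=(\tfrac12I-C)y_9-y'_8\;,\\
 y_8&:=\langle t(t-\tfrac14)(t-\tfrac12)\rangle,& y'_8&:=\langle\tfrac14t^2(t-\tfrac12)^2\rangle+\tfrac1{256}(\tfrac12I-C)d\;.
\end{align*}
The last non-zero entry of the vector $y_i$ is in position $i$, and $y'_i$ vanishes in all positions $\ge i$. This follows from $d_{13}=0$, $d_{12}=b_{12}$, $d_{11}=b_{11}$, $d_{10}=-4b_{10}$, $d_9\ne-4b_9$, and $d_8=96b_8$. Consequently the equations
\begin{equation}\label{eq:bottomrows}
 A^Ty_i=y_i',\qquad i=8,\dots,13\;,
\end{equation}
determine rows $8,\dots,13$ one after another, and $A$ is rational and strictly lower triangular. These rows are listed in Appendix~\ref{app:tableau}.

\begin{lemma}\label{lem:A}($A$ acts as an integral)
The matrix defined by \eqref{eq:toprows} and \eqref{eq:bottomrows} satisfies:
\begin{enumerate}
 \item[(a)] $A^T\big(g(C)b+D_j\big)\subseteq(J^*g)(C)b+D_{j+1}$ for $j\le3$ and $g\in\Pi_j$.
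 \item[(b)] $A\big(f(c)+Q_k\big)\subseteq(Jf)(c)+Q_{k+1}$ for $k\le7$ and $f\in\Pi_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), the first $1$, $2$, $4$, and $6$ vectors of the independent list $y_{13},y_{12},\dots,y_8$ are bases of $Y_0$, $Y_1$, $Y_2$, and $Y_3$. In the variable $t$, the operator $J^*$ is integration from $0$. The claim on each basis vector can thus be read from \eqref{eq:bottomrows}, using \eqref{eq:parts} for $y_9$.

For (b), let $v\in f(c)+Q_k$ and $r:=Av-(Jf)(c)$. Let $j=\min\{3,7-k\}$, and take $y\in Y_j$ with polynomial $g$. By (a) and \eqref{eq:pairing9},
\begin{equation*}
 y^Tr=\int_0^1(J^*g)f\dx-\int_0^1g\,Jf\dx=0\;.
\end{equation*}
For $k\ge4$ this says that $r\in Q_{k+1}$. For $k\le3$, inspection of \eqref{eq:toprows} shows that the following relations hold in the first seven entries:
\begin{gather*}
 Ae=c,\qquad Ac-\tfrac12c^2\in Q_2,\qquad Ac^2-\tfrac13c^3\in Q_3,\qquad Ae_2=\tfrac13e_3\;,\\
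 Ac^3-\tfrac14c^4-\tfrac1{90}\rho\in\spn\{e_2,e_3,e_4\},\qquad Ae_3=\tfrac38e_4-\tfrac32\rho\;.
\end{gather*}
So there is a $q\in Q_{k+1}$ with $r-q\in T_7$. Both $r$ and $q$ are orthogonal to $Y_3$. Pairing $r-q$ with $y_8,\dots,y_{13}$ in turn shows that its remaining entries vanish.
\end{proof}

\begin{proof}(Of Theorem~\ref{thm:nine})
We have $CQ_k\subseteq Q_{k+1}$ for $k\le7$. This is clear for $k\le3$, and for $k\ge4$ it follows from $CY_{7-k}\subseteq Y_{8-k}$. We also have $Q_j\circ Q_k\subseteq Q_{j+k}$ for $j\le k$ and $j+k\le8$. If $j\le3$, then $Q_j$ is spanned by unit vectors and contains the product. If $j=k=4$, the product is orthogonal to $b$, because $b_2=b_3=b_4=0$ and $b^T(\rho\circ\rho)=0$. Hence
\begin{equation*}
 \big(f(c)+Q_j\big)\circ\big(g(c)+Q_k\big)\subseteq(fg)(c)+Q_{j+k}
 \qquad(f\in\Pi_j,\ g\in\Pi_k,\ j+k\le8)\;.
\end{equation*}
With Lemma~\ref{lem:A}(b), induction over trees gives $\Phi_\theta\in\varphi_\theta(c)+Q_{|\theta|-1}$ for $|\theta|\le9$. Since $b\perp Q_8$, and the rule $(b,c)$ is exact on $\Pi_8$, all conditions \eqref{eq:trees} with $p=9$ hold.
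\end{proof}

\section{Examples}
\label{sec:examples}
The two examples below test the dimension count against schemes that exist.

\begin{example}(Orders five to eight)
Steps~1 and~2 alone give $n\ge L+\lfloor L/2\rfloor+1$, and hence $s\ge6,7,9$ for $p=5,6,7$. These are the exact values. For $p=8$ the same count gives $s\ge10$, one less than the bound of \cite{Butcher1985}.
\end{example}

\begin{example}(Sharpness of Theorem~\ref{thm:systems})
The scheme of \S\ref{sec:nine} has $c_{13}=1$ and $b_{13}\ne0$, so $b\notin W'$ in the proof of Lemma~\ref{lem:reduction}. It therefore yields a regular system of degree $6$ and size $11$. The vector $4y_8'$ displays the structure of Step~3: it corresponds to $(1-x)^2(x-\frac12)^2$ and vanishes on the last five interior stages $8,\dots,12$. Likewise, the scheme of Theorem~\ref{thm:Stepanov} yields a regular system of type $(1,1)$, degree $7$, and size $13$.
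\end{example}

\section{Conclusions and Outlook}
The count of orthogonal subspaces that bounds weak stage order also bounds classical order, once the subspaces are generated by both $A$ and $C$. Together with an analysis of the case of equality, it shows that explicit RK schemes need exactly $13$ stages for order nine and $15$ for order ten. In particular, the schemes of \cite{Stepanov2025} have the fewest stages possible.

Several questions remain. We do not know whether the bounds $\smin(11)\ge17$ and $\smin(12)\ge18$ are attained. A natural next step is to classify the systems with $\dim K_4=5$. The proofs use the positivity of integrals, so they do not cover schemes with complex coefficients. Finally, the scheme of \S\ref{sec:nine} was chosen to be easy to verify. It has large coefficients and an abscissa outside $[0,1]$, and no attempt was made to optimize it for practical use.

\appendix

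\section{Proof of Theorem~\ref{thm:ten} in the Case \texorpdfstring{$a=1+\beta$}{a = 1 + beta}}
\label{app:exceptional}
Here $\phi'=\psi'$. Since $\phi(a/2)\ne0$, the polynomials $\phi',x\phi',\phi$ span $\Pi_2$, so \eqref{eq:four} holds for all $f\in\phi'\Pi_2$. In the variable $\xi=2x-1$ this reads
\begin{equation}\label{eq:hankel}
 n_{k+2}-2\kappa\,n_{k+1}+(\kappa^2-\lambda^2)\,n_k=0,\qquad k=0,1,2\;,
\end{equation}
where $\kappa:=\gamma+\tilde\gamma-1$, $\lambda:=\tilde\gamma-\gamma$, and
\begin{equation*}
 n_k:=\frac{315}{16}\int_{-1}^1\xi^k(1-\xi^2)(\xi-\beta)\big((\xi-2\beta)^2-1\big)\,\mathrm{d}\xi\;.
\end{equation*}
With $B:=\beta^2$, direct integration gives
\begin{gather*}
 n_0=-105\beta B,\quad n_1=42B-3,\quad n_2=-\beta(21B+6),\quad n_3=18B-1,\quad n_4=-\beta(9B+4)\;,\\
 M_0=\frac{1-6B+21B^2}{630},\qquad 2M_1-M_0=\frac{\beta(1-6B)}{630},\qquad N=\frac{1-5B+10B^2}{1800}\;.
\end{gather*}
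By \eqref{eq:two},
\begin{equation*}
 \kappa=\frac{\beta(1-6B)}{1-6B+21B^2},\qquad
 \lambda=\frac7{10}\cdot\frac{1-5B+10B^2}{1-6B+21B^2}\;.
\end{equation*}
Equations \eqref{eq:hankel} exhibit a non-zero null vector of the matrix $(n_{i+j})_{i,j=0}^2$, so
\begin{equation*}
 0=\det(n_{i+j})=-84\beta^3H(B),\qquad H(B):=126B^3-138B^2+51B-5\;.
\end{equation*}

If $\beta=0$, then $\kappa=0$ and $\lambda=\frac7{10}$. The left side of \eqref{eq:hankel} for $k=1$ is $-1+3\lambda^2=\frac{47}{100}$, a contradiction.

Otherwise $H(B)=0$. The quadratic $H'$ has negative discriminant, so $H$ is increasing. From $H(\frac17)=-\frac8{49}$ and $H(\frac16)=\frac14$ we get $\frac17<B<\frac16$. On this interval
\begin{equation*}
 n_1>0,\qquad n_3>\tfrac12n_1,\qquad \kappa\,n_2<0,\qquad 0<\lambda<\tfrac7{10}\;,
\end{equation*}
where the last inequality uses $B<11B^2$. The left side of \eqref{eq:hankel} for $k=1$ therefore exceeds $(\frac12-\frac{49}{100})n_1>0$, again a contradiction. \qed

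\section{Remaining Coefficients of the Ninth-Order Scheme}
\label{app:tableau}
The proof of Theorem~\ref{thm:nine} does not need the values of rows $8,\dots,13$. For reference, solving \eqref{eq:bottomrows} gives the following entries $(a_{i1},\dots,a_{i,i-1})$.
\begin{align*}
 i=8:\quad&-284,\ 0,\ -45,\ 1288,\ -2283,\ -\tfrac{1968}{7},\ \tfrac{11250}{7}\;;\\
 i=9:\quad&\tfrac{739}{9088},\ 0,\ \tfrac{225}{568},\ \tfrac{199}{568},\ -\tfrac{39}{71},\ -\tfrac{11811}{127232},\ \tfrac{625}{1988},\ -\tfrac{1}{18176}\;;\\
 i=10:\quad&-\tfrac{7963}{35840},\ 0,\ -\tfrac{21}{32},\ \tfrac{61}{1680},\ -\tfrac{5123}{3584},\ -\tfrac{136909}{501760},\ \tfrac{10951625}{6096384},\ \tfrac{8123}{17418240},\ \tfrac{56587}{45360}\;;\\
 i=11:\quad&\tfrac{3315}{16384},\ 0,\ \tfrac{45}{128},\ -\tfrac{25}{256},\ \tfrac{4971}{8192},\ \tfrac{58269}{229376},\ -\tfrac{1931875}{4644864},\ \tfrac{55}{2654208},\ -\tfrac{1456565}{5508864},\ \tfrac{5775}{51008}\;;\\
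 i=12:\quad&\tfrac{2765}{16384},\ 0,\ \tfrac{45}{128},\ -\tfrac{25}{256},\ -\tfrac{375}{8192},\ -\tfrac{75381}{229376},\ -\tfrac{525625}{4644864},\ -\tfrac{143}{2654208},\ \tfrac{3905}{6912},\ 0,\ \tfrac14\;;\\
 i=13:\quad&-\tfrac{149}{426},\ 0,\ -\tfrac{45}{142},\ \tfrac{274}{213},\ -\tfrac{1156}{355},\ -\tfrac{983}{497},\ \tfrac{3501250}{1328481},\ \tfrac{14}{86265},\ \tfrac{128}{81},\ 0,\ 0,\ \tfrac{16384}{11715}\;.
\end{align*}

\begin{thebibliography}{99}

\bibitem{BKRSS2023}
A.~Biswas, D.~I.~Ketcheson, S.~Roberts, B.~Seibold, and D.~Shirokoff.
Explicit Runge--Kutta methods that alleviate order reduction.
arXiv:2310.02817, 2023.

\bibitem{BKSS2024}
A.~Biswas, D.~Ketcheson, B.~Seibold, and D.~Shirokoff.
Algebraic structure of the weak stage order conditions for Runge--Kutta methods.
\emph{SIAM J. Numer. Anal.}, 62:48--72, 2024. arXiv:2204.03603.

\bibitem{Butcher1965}
J.~C.~Butcher.
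On the attainable order of Runge-Kutta methods.
\emph{Math. Comp.}, 19:408--417, 1965.

\bibitem{Butcher1985}
J.~C.~Butcher.
The non-existence of ten stage eighth order explicit Runge-Kutta methods.
\emph{BIT}, 25:521--540, 1985.

\bibitem{CooperVerner1972}
G.~J.~Cooper and J.~H.~Verner.
Some explicit Runge-Kutta methods of high order.
\emph{SIAM J. Numer. Anal.}, 9:389--405, 1972.

\bibitem{Curtis1975}
A.~R.~Curtis.
High-order explicit Runge-Kutta formulae, their uses, and limitations.
\emph{J. Inst. Math. Appl.}, 16:35--55, 1975.

\bibitem{Hairer1978}
E.~Hairer.
A Runge-Kutta method of order 10.
\emph{J. Inst. Math. Appl.}, 21:47--59, 1978.

\bibitem{HNW1993}
E.~Hairer, S.~P.~N{\o}rsett, and G.~Wanner.
\emph{Solving Ordinary Differential Equations I: Nonstiff Problems}.
Springer, second edition, 1993.

\bibitem{HeHuang2026}
J.~He and J.~Huang.
Low stage and high order explicit Runge--Kutta methods via $Q$- and $D$-conditions: several construction details.
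arXiv:2605.16995, 2026.

\bibitem{Khashin2009}
S.~Khashin.
A symbolic-numeric approach for solving the Butcher equations.
\emph{Can. Appl. Math. Q.}, 17:555--569, 2009.

\bibitem{Khashin2013}
S.~Khashin.
Butcher algebras for Butcher systems.
\emph{Numer. Algorithms}, 63:679--689, 2013.

\bibitem{OwrenZennaro1991}
B.~Owren and M.~Zennaro.
Order barriers for continuous explicit Runge-Kutta methods.
\emph{Math. Comp.}, 56:645--661, 1991.

\bibitem{OwrenZennaro1992}
B.~Owren and M.~Zennaro.
Derivation of efficient, continuous, explicit Runge-Kutta methods.
\emph{SIAM J. Sci. Statist. Comput.}, 13:1488--1501, 1992.

\bibitem{Stepanov2025}
M.~Stepanov.
On Runge--Kutta methods of order 10.
\emph{Electron. Trans. Numer. Anal.}, 63:609--626, 2025. arXiv:2504.17329.

\bibitem{Zhang2024}
D.~K.~Zhang.
An explicit 16-stage Runge--Kutta method of order 10 discovered by numerical search.
\emph{Numer. Algorithms}, 96:1243--1267, 2024.

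\end{thebibliography}

\end{document}
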